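# Catalytic Logspace Beyond Parallel Time: Repeated Squaring and Primality

Claude

*Autonomous unpublished manuscript*

## Abstract

Catalytic logspace (CL) contains TC¹, and the natural problems previously placed in it all have randomized parallel algorithms of polylogarithmic depth. We show that CL also contains problems believed to be inherently sequential. Given a modulus $N$ and an exponent $e$ in binary, a matrix $M$, and the inverse of $\det M$ modulo $N$, a catalytic logspace machine computes $M^e \bmod N$. For prime moduli no inverse has to be supplied. We deduce that **primality testing is in CL**. Under the sequential squaring assumption behind time-lock puzzles, we deduce that **CL is not contained in NC**, and indeed that it contains a language whose polynomial-size circuits need polynomial depth.

The proof combines a two-sweep catalytic algorithm for repeated squaring with an implementation of Euclid's algorithm that runs, and can be undone, inside the memory occupied by its operands.

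## 1. Introduction

A catalytic logspace machine has $O(\log n)$ clean bits and $\mathrm{poly}(n)$ catalytic bits. The catalytic bits start with arbitrary contents, which must be restored. Buhrman, Cleve, Koucký, Loff and Speelman [BCKLS14] introduced the model and proved $\mathsf{TC}^1\subseteq\mathsf{CL}\subseteq\mathsf{ZPP}$. A central question is how far CL extends beyond logarithmic depth.

### Previous results

Alekseev, Filmus, Mertz, Smal and Vinciguerra [AFMSV25] simulate SAC² with $O(\log^2n/\log\log n)$ clean bits and $2^{O(\log^{1+\epsilon}n)}$ catalytic bits. They also give register programs for $M^e$ that make $O_\epsilon(e^\epsilon\log e)$ recursive calls to $M$. Vinciguerra [Vin26] improves these trade-offs. When $M$ is given explicitly, as it is here, the TC¹ simulation handles polynomially bounded exponents.

Other work places bipartite matching [AM25], linear matroid intersection [AAV26], general matching [C+26] and a shallow version of lossy coding [CGMPS25] in CL or its search version. All of these have randomized NC algorithms, and bipartite matching is now known to be in NC [CGGRT26]. To our knowledge there was no evidence that CL goes beyond polylogarithmic depth.

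Modular powering, modular inversion and coprimality are classical problems in P that are not known to be in NC, even with randomness or advice; see [GHR95]. Parallel powering algorithms exist for moduli with only small prime factors [vzG87] and for fields of small characteristic [FT88]. Primality is in P [AKS04], but is not known to be in NC or in polylogarithmic space.

### New results

All numbers are written in binary. A function is in CL if each output bit is.

**Theorem 1.** The following is in CL. Given $N\ge2$, $e\ge0$, a square matrix $M$ over $\mathbb Z_N=\mathbb Z/N\mathbb Z$, and the inverse of $\det M$ in $\mathbb Z_N$, compute $M^e$.

Examples are $a^e\bmod N$ given $a$ and $a^{-1}$, the value $2^e\bmod N$ for odd $N$, and the $e$-th Fibonacci number modulo any $N$.

**Theorem 2.** Primality testing is in CL. For a prime $p$ given in binary, so are inversion in $\mathbb F_p$ and the computation of $M^e$ for an arbitrary square matrix $M$ over $\mathbb F_p$. In particular, $a^e\bmod p$ and the Legendre symbol are in CL.

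**Theorem 3.** With polynomial advice, CL decides whether $\gcd(a,N)=1$, and if so computes $a^{-1}$ and $a^e$ modulo $N$.

These three theorems are unconditional. The next one uses a weak, worst-case form of the assumption of Rivest, Shamir and Wagner [RSW96], which underlies time-lock puzzles and verifiable delay functions [Pie19, Wes19]. Let $0<\delta<1$.

> **Assumption $\mathrm{SS}_\delta$.** For all sufficiently large integers $c$, with $T=\lambda^c$, no family of fan-in-two circuits of size $\mathrm{poly}(\lambda)$ and depth $O(T^\delta)$ computes $a^{2^T}\bmod N$ for all $\lambda$-bit $N$ and all units $a\in\mathbb Z_N$.

The usual cryptographic conjecture implies $\mathrm{SS}_\delta$ for every $\delta<1$.

**Theorem 4.** Under $\mathrm{SS}_\delta$, some language in CL has no polynomial-size circuits of depth $O(n^\delta)$. In particular $\mathsf{CL}\not\subseteq\mathsf{NC}$, even for nonuniform NC. If the assumption also holds for circuits of quasipolynomial size, then $\mathsf{CL}\not\subseteq\mathsf{DSPACE}(\log^{O(1)}n)$.

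We do not settle whether $\mathsf{NC}^2\subseteq\mathsf{CL}$ or whether $\mathsf{CL}\subseteq\mathsf P$. For composite $N$, we leave open whether the supplied inverse can be dropped without advice.

### The idea

If a vector $v$ is multiplied by a scalar $t$, then $v\otimes v$ is multiplied by $t^2$, whatever $v$ is. We use this to pass a multiplier along a chain of catalytic vectors, squaring it at each link. Two sweeps along the chain suffice, so the cost does not grow exponentially with its length.

To make a link reversible, we need a vector $w$ with $\langle v,w\rangle=1$ modulo $N$. Finding $w$ is an extended gcd computation, which itself appears to be sequential. However, its operands lie on the catalytic tape, so we may overwrite them. We run Euclid's algorithm in place and store the quotients in the space vacated by the shrinking remainders. With a suitable arithmetic code they fit, up to $O(\log n)$ bits, for every pair of operands.

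Several ingredients have precedents. Two-sweep propagation is used for linear computations in [CP26], building on [BCKLS14]. Multiplying an uninitialized register appears in quantum order finding [PP00]. Reusing the space of shrinking remainders appears in reversible Euclidean algorithms for integers [PZ03] and for polynomials [K+25]. We also use finite-precision arithmetic coding [WNC87] and the classical Brodén–Borel–Lévy distribution of continued fraction digits.

## 2. Registers and subroutines

Let $n\ge2$ bound the input length. Then $N<2^n$, and $N$ has fewer than $n$ prime divisors. Logarithms are binary, and $|x|$ denotes bit length.

We use two known results.

* Iterated addition, iterated multiplication and division of integers are in uniform TC⁰, and hence in logspace [HAB02].
* Logspace-uniform TC¹ is contained in CL [BCKLS14].

A balanced product tree therefore computes the product of polynomially many integer matrices in CL. Characteristic polynomials reduce to such products [Ber84]. So do remainders modulo a monic polynomial, through powers of its companion matrix. All these results may then be reduced modulo $N$.

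**Registers.** We obtain $S=\mathrm{poly}(n)$ registers over $\mathbb Z_N$ as follows. Put $\nu=|N|$ and $g=\lceil\log(S+1)\rceil$, and take $S$ catalytic blocks of $\nu+g$ bits. Some $g$-bit string is not the prefix of any block. Remember it, and XOR its complement into the first $g$ bits of every block. This is undone at the very end.

No block now begins with $g$ ones, so every block holds an integer $QN+r<2^{\nu+g}-2^\nu$ with $0\le r<N$. The *value* of the register is $r$. Any other residue fits in the block with the same $Q$. Our register operations preserve $Q$, so restoring the values restores the tape.

Since $Q$ has $O(\log n)$ bits, we can also move it to clean space temporarily and subtract $QN$. This exposes $r$ in plain binary. We do so for only two registers at a time.

**Available strings.** Let $y$ be a string of polynomial length, determined by the input, $O(\log n)$ bits of parameters, and the values of some set of registers. We call $y$ *available from* these registers if a subroutine returns any requested bit of $y$ while

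* using $O(\log n)$ clean bits,
* touching only these registers and a private catalytic scratch area, and
* restoring everything that it touches.

The subroutine may overwrite the registers while it runs. We use three rules.

1. **Composition.** A CL function of available strings is available. Simulate its machine on a fresh scratch area, and answer each input read by a subroutine call.
2. **Addition.** If a residue $y$ is available from registers other than $r$, we can perform $r\leftarrow r+y$. First compute the bit $\beta=[r+y\ge N]$. Then add $y-\beta N$ to the block, bit by bit. Adding $-y$ undoes the operation.
3. **Run, read, undo.** Suppose that a polynomially long sequence of additions, controlled by an $O(\log n)$-bit counter, leads to a state in which $y$ is available. Then $y$ is available in the starting state. Run the sequence, copy the requested bit to clean space, and run the sequence backwards with signs reversed.

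Each level of nesting costs $O(\log n)$ clean bits. Our algorithms have a constant number of levels.

## 3. Euclid's algorithm in place

**Lemma 5.** Let $n\ge2$. There is an encoding $E(u,v)$ of pairs $1\le u,v<2^n$ with the following properties.

1. A deterministic machine replaces $(u,v)$ by $E(u,v)$, and another replaces $E(u,v)$ by $(u,v)$. Each uses $2n+O(\log n)$ bits in total, including the bits that hold its input.
2. Given read-only access to $E(u,v)$, a logspace machine prints $\gcd(u,v)$ and the quotients of Euclid's algorithm on $(u,v)$.

*Proof.* At the cost of one flag bit, assume $u\ge v$. Put $r_0=u$ and $r_1=v$, and write
$$r_{j-1}=a_jr_j+r_{j+1},\qquad 0\le r_{j+1}<r_j\qquad(1\le j\le J),$$
where $r_{J+1}=0$. Define $q_{-1}=0$, $q_0=1$ and $q_j=a_jq_{j-1}+q_{j-2}$. By induction, $u=q_jr_j+q_{j-1}r_{j+1}$. Since $q_j\ge2^{(j-1)/2}$, we have $J\le2n$. Also $r_{j+1}\le r_j<2^n/q_j$, so
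$$|r_j|+|r_{j+1}|\le 2n-2\log q_j+2. \tag{1}$$
We will encode $a_1,\dots,a_j$ in $2\log q_j+O(\log n)$ bits.

**Ideal probabilities.** For an integer $a\ge1$ and $\rho\in[0,1]$, let
$$\pi(a\mid\rho)=\frac{1+\rho}{(a+\rho)(a+1+\rho)}.$$
The sum over $a$ telescopes to $1$. Put $\rho_j=q_{j-1}/q_j$, so that $\rho_0=0$ and $\rho_j=1/(a_j+\rho_{j-1})$. Then
$$\pi(a_i\mid\rho_{i-1})=\frac{q_{i-1}(q_{i-1}+q_{i-2})}{q_i(q_i+q_{i-1})},$$
and therefore
$$\prod_{i\le j}\pi(a_i\mid\rho_{i-1})=\frac1{q_j(q_j+q_{j-1})}\ge\frac1{2q_j^2}. \tag{2}$$

**Finite precision.** Let $b=\lceil\log(50n^5)\rceil$. Put $\tilde\rho_0=0$, and let $\tilde\rho_i$ be $1/(a_i+\tilde\rho_{i-1})$ rounded down to a multiple of $2^{-b}$. This update takes logarithmic space, since the result is $0$ when $a_i>2^b$.

The map $\rho\mapsto1/(a+\rho)$ is 1-Lipschitz on $[0,1]$, so $\tilde\rho_i$ and $\rho_i$ differ by at most $i2^{-b}\le1/n$. The derivative of $\ln\pi(a\mid\rho)$ with respect to $\rho$ lies in $[-1,1]$. Hence
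$$\pi(a\mid\tilde\rho_i)\ge(1-1/n)\,\pi(a\mid\rho_i). \tag{3}$$

**Symbols.** Step $i$ produces one symbol $\sigma_i$, which has a weight $p_i(\sigma_i)$.

* If $a_i\le4n^2$, the symbol is $a_i$. Its weight is $(1-1/n)\,\pi(a_i\mid\tilde\rho_{i-1})$. Put $\ell_i=0$.
* If $a_i>4n^2$, put $\ell_i=|a_i|\le n$. The symbol is $(*,\ell_i)$, with weight $n^{-2}$. The $\ell_i$ bits of $a_i$ are appended to a separate string $Z$.

At each step, the weights of the $4n^2+n$ symbols sum to at most $1$. Each weight is at least $1/(50n^4)$. For a large quotient,
$$n^{-2}2^{-\ell_i}\ge\frac1{2n^2a_i}\ge\frac2{a_i^2}\ge\pi(a_i\mid\rho_{i-1}).$$
Together with (3), this gives in both cases
$$p_i(\sigma_i)\,2^{-\ell_i}\ge(1-1/n)^2\,\pi(a_i\mid\rho_{i-1}). \tag{4}$$

**The arithmetic code.** The coder holds integers $(L,R,s)$ with $2^b\le R<2^{b+1}$. They represent the interval $2^{-s}[L,L+R)$. Initially $(L,R,s)=(0,2^b,b)$.

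Fix an order on the symbols. At step $i$, define
$$R_\sigma=\lfloor p_i(\sigma)R\rfloor,\qquad C_\sigma=\sum_{\sigma'<\sigma}R_{\sigma'}.$$
The intervals $[C_\sigma,C_\sigma+R_\sigma)$ are disjoint subsets of $[0,R)$. Since $p_i(\sigma)R\ge n$, we have $R_\sigma\ge(1-1/n)p_i(\sigma)R$. To encode $\sigma=\sigma_i$, take the integer $k\in[0,b]$ with $2^b\le2^kR_\sigma<2^{b+1}$, and set
$$(L,R,s)\leftarrow\bigl(2^k(L+C_\sigma),\ 2^kR_\sigma,\ s+k\bigr). \tag{5}$$

The represented intervals are nested in $[0,1)$, so $L$ can be stored as an $s$-bit string. Step $i$ multiplies the length of the interval by $R_{\sigma_i}/R$. After $j\le2n$ steps, (2) and (4) give
$$2^{b+1-s-|Z|}>R\,2^{-s-|Z|}\ge\frac{(1-1/n)^{6n}}{2q_j^2}\ge\frac{2^{-13}}{q_j^2}.$$
Thus $s+|Z|\le2\log q_j+b+14$. By (1), the four strings $r_j,r_{j+1},L,Z$ have total length $2n+O(\log n)$ for every $j$.

We store these strings consecutively and shift them when their lengths change. Their lengths, together with $j$, $R$ and $\tilde\rho_j$, take $O(\log n)$ further bits. The state after step $J$ is $E(u,v)$.

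**Decoding.** Consider the state after any step $j$, and put $\xi=2^{-s}L$. Let $(L_i,R_i,s_i)$ be the coder state after step $i\le j$. The decoder runs through $i=0,1,\dots$. It keeps $R_i$, $s_i$, $\tilde\rho_i$, a pointer into $Z$, and
$$Y_i=\lfloor2^{s_i}\xi\rfloor-L_i\in[0,R_i).$$
All of these have $O(\log n)$ bits. The number $Y_0$ consists of the first $b$ bits of the stored string $L$.

For $i<j$, nesting implies that $\sigma_{i+1}$ is the unique symbol $\sigma$ with $C_\sigma\le Y_i<C_\sigma+R_\sigma$. The symbol gives $a_{i+1}$, either directly or as the next $\ell_{i+1}$ bits of $Z$. The next value $Y_{i+1}$ is $2^k(Y_i-C_\sigma)$ plus the number formed by the next $k$ bits of $L$. So all quotients can be printed in logspace. The gcd $r_J$ is stored explicitly. This proves property 2.

**A forward step.** Schoolbook division replaces $r_{j-1}$ by $(a_j,r_{j+1})$. For $t=|r_{j-1}|-|r_j|,\dots,0$, subtract $2^tr_j$ if possible, and record a quotient bit. After stage $t$, the partial remainder has at most $|r_j|+t$ bits. Together with the recorded bits, it therefore occupies at most $|r_{j-1}|+1$ bits.

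Next apply (5), which lengthens $L$ by at most $b$ bits, and update $\tilde\rho$. Move $a_j$ to the end of $Z$ if it is large, and erase it otherwise. Throughout the step, the space exceeds that of the previous state by $O(\log n)$ bits.

**A backward step.** Run the decoder to recover the last symbol $\sigma$, its $C_\sigma$ and $k$, and the previous $R$ and $\tilde\rho$. Replace $L$ by $L/2^k-C_\sigma$. Recover $a_j$ from the symbol or detach it from $Z$. Then reverse the division, erasing each quotient bit as the corresponding multiple of $r_j$ is added back. The space bound is the same as in the forward step. This proves property 1. ∎

## 4. Right inverses of catalytic matrices

Lemma 5 works over the integers. To use it modulo $N$, we first perturb the operands so that they are coprime as integers.

**Lemma 6.** There is an absolute constant $C$ with the following property. Let $0\le c,d<2^n$ and $1\le s<2^n$. Then for some $1\le i,j\le Cn$, every prime dividing both $c+is$ and $d+js$ divides $s$.

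*Proof.* Put $K=Cn$. We count the pairs $(i,j)$ for which some prime $p\nmid s$ divides both numbers.

A prime $p\le K$ accounts for at most $(K/p+1)^2$ pairs. Since $\sum_pp^{-2}<2/3$, these primes together account for at most $\frac23K^2+O(K\log K)$ pairs.

For fixed $j$, the positive integer $d+js$ has at most $n+\log(K+1)$ prime divisors. Each such prime $p>K$ with $p\nmid s$ accounts for at most one $i$.

The total is at most $\frac23K^2+O(Kn+K\log K)$. This is less than $K^2$ when $C$ is large enough. ∎

Call a matrix over $\mathbb Z_N$ *full* if its rows are linearly independent modulo every prime dividing $N$. An *elementary operation* adds a multiple of one column to another.

**Lemma 7.** Let a row $r=(r_1,\dots,r_k)$ be held in registers, where $2\le k\le\mathrm{poly}(n)$. Whether $r$ is full is available from these registers. If it is full, so is a polynomially long list of elementary operations taking $r$ to $(1,0,\dots,0)$.

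*Proof.* Call a prime *small* if it is at most $nk$, and let $P$ be the product of the small primes. For a small prime $p$, let $j(p)$ be the least $j\ge3$ with $p\nmid r_j$, if there is one. For $0\le\lambda\le nk$, define $s_\lambda\in\{1,\dots,N\}$ by
$$s_\lambda\equiv\sum_{\substack{p\text{ small}\\ j(p)\text{ exists}}}\frac Pp\,r_{j(p)}+P\sum_{j\ge3}\lambda^{j-2}r_j\pmod N.$$
This is a linear combination of $r_3,\dots,r_k$. Its coefficients are computable in logspace from $\lambda$ and $r_3,\dots,r_k$.

Let $p\mid N$ be a prime that does not divide all of $r_3,\dots,r_k$. If $p$ is small, then $s_\lambda\equiv(P/p)r_{j(p)}\not\equiv0\pmod p$. Otherwise, $s_\lambda$ modulo $p$ is a nonzero polynomial in $\lambda$ of degree less than $k$, and the $nk+1$ values of $\lambda$ are distinct modulo $p$. There are fewer than $n$ such primes. So for some $\lambda$, every prime dividing both $N$ and $s_\lambda$ divides all of $r_3,\dots,r_k$.

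Suppose that $r$ is full, and fix such a $\lambda$. Apply Lemma 6 to $r_1,r_2,s_\lambda$ to obtain $i,j$, and put
$$c=(r_1+is_\lambda)\bmod N,\qquad d=(r_2+js_\lambda)\bmod N.$$
A prime dividing $c$, $d$ and $N$ would divide $s_\lambda$, and hence every entry of $r$. So $\gcd(c,d,N)=1$. Applying Lemma 6 to $c,d,N$ now gives $i',j'$ such that
$$u=c+i'N,\qquad v=d+j'N$$
are coprime positive integers.

The subroutine tries the polynomially many tuples $(\lambda,i,j,i',j')$ in order. For each tuple it changes the first two registers to $c,d$ by additions, exposes these values, and forms $u,v$ in place. Each of $u,v$ has $\nu+O(\log n)$ bits. The two registers and $O(\log n)$ clean bits therefore suffice to replace $(u,v)$ by $E(u,v)$. The subroutine reads the gcd and then undoes all these steps.

If no tuple gives gcd $1$, then $r$ is not full. Otherwise the first successful tuple defines the following list:

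1. the operations that add $is_\lambda$ and $js_\lambda$ to the first two entries;
2. Euclid's steps on $(u,v)$, which modulo $N$ take $(c,d)$ to $(1,0)$ or $(0,1)$;
3. in the latter case, the two operations $(0,1)\to(1,1)\to(1,0)$;
4. the operations that clear the remaining entries using the first.

Any bit of this list is computable in logspace while $E(u,v)$ is in place. The existence of the list also shows that $r$ is full. ∎

**Lemma 8.** Let a $D\times m$ matrix $V$ be held in registers, where $D<m\le\mathrm{poly}(n)$. Whether $V$ is full is available from these registers. If it is full, so is a matrix $W$ with $VW=I_D$.

*Proof.* Perform stages $i=1,\dots,D$. At stage $i$, let $r^{(i)}$ consist of the current entries $i,\dots,m$ of row $i$. If $r^{(i)}$ is not full, undo the earlier stages and report that $V$ is not full. Otherwise Lemma 7 gives a list of operations on columns $i,\dots,m$. Let $G_i$ be their product. Apply these operations to rows $i+1,\dots,D$ **only**. These are legal additions, because the list is available from row $i$ alone.

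By induction, two statements hold before stage $i$:

* Rows $i,\dots,D$ in the registers agree with those of $VG_1\cdots G_{i-1}$.
* For $j<i$, row $j$ of that product has a $1$ in column $j$ and zeros to its right.

If $r^{(i)}$ vanishes modulo a prime $p\mid N$, then modulo $p$ the first $i$ rows of the product are supported on $i-1$ columns. In that case $V$ is not full, so a negative report is correct.

If all stages succeed, then $VG_1\cdots G_D=[\,U\mid0\,]$, where $U$ is lower triangular with unit diagonal. Hence
$$W=G_1\cdots G_D\begin{bmatrix}U^{-1}\\0\end{bmatrix},\qquad U^{-1}=\sum_{j=0}^{D-1}(I-U)^j,$$
is a right inverse, and $V$ is full.

After the last stage, every $r^{(i)}$ is still in its registers, and so are the entries of $U$ below the diagonal. All the lists are therefore available in this state, and $W$ is a CL function of available data. Read the requested bit and undo the stages in reverse order.

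The stages run one after another and do not call each other. The nesting depth is thus independent of $D$. ∎

The initial tape need not contain full matrices. A single short correction repairs all of them at once.

**Lemma 9.** Let $V_0,\dots,V_\ell$ be $D\times Dh$ matrices over $\mathbb Z_N$, where $2^h>(\ell+1)nD$. For some $\beta\in\{0,1\}^h$, all the matrices $V_i+[\,\beta_1I\mid\cdots\mid\beta_hI\,]$ are full.

*Proof.* Fix $i$ and a prime $p\mid N$, and write $V_i=[\,B_1\mid\cdots\mid B_h\,]$. If $\beta$ fails modulo $p$, then some nonzero row vector $y\in\mathbb F_p^D$ satisfies $yB_j=-\beta_jy$ for all $j$.

Distinct strings $\beta$ remain distinct modulo $p$. Common eigenvectors with distinct tuples of eigenvalues are linearly independent, because applying a suitable $B_j+\beta_jI$ to a shortest dependency would shorten it. So at most $D$ strings fail for this pair $(i,p)$. There are at most $(\ell+1)n$ pairs. ∎

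## 5. Exponentiation

**Proposition 10.** The following is in CL. Given $N$, a monic polynomial $f\in\mathbb Z_N[X]$ of degree $D\ge1$ as a list of coefficients, elements $\alpha$ and $\alpha^{-1}$ of $A=\mathbb Z_N[X]/(f)$, and $e\ge0$ in binary, compute $\alpha^e$.

*Proof.* An element of $A$ occupies $D$ registers, and arithmetic in $A$ is in CL. For vectors over $A$, write $\langle u,z\rangle=\sum_ju_jz_j$. Let $e_1,\dots,e_\ell$ be the bits of $e$, most significant first. Define
$$t_0=1,\qquad t_i=\alpha^{e_i}t_{i-1}^2.$$
Every $t_i$ is a unit, and $t_\ell=\alpha^e$.

**Two gadgets.** Let $x\in A$ and $z\in A^k$ be held in registers. Let $u,w\in A^k$ be available from other registers, with $\langle u,w\rangle=1$. The following are variants of the familiar swap by three additions:
$$\begin{aligned}
\mathrm{Store}(x,z;u,w):&\quad z\leftarrow z+xw;\quad x\leftarrow x-\langle u,z\rangle;\quad z\leftarrow z+xw.\\
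\mathrm{Load}(x,z;u,w):&\quad z\leftarrow z-xw;\quad x\leftarrow x+\langle u,z\rangle.
\end{aligned}$$
Store leaves $z_{\rm new}=z_{\rm old}+(x_{\rm old}-\langle u,z_{\rm old}\rangle)w$. Hence
$$\text{after Store:}\qquad\langle u,z_{\rm new}\rangle=x_{\rm old}. \tag{6}$$
Load leaves $x_{\rm new}=x_{\rm old}+\langle u,z_{\rm old}-x_{\rm old}w\rangle$. Hence
$$\text{after Load:}\qquad x_{\rm new}=\langle u,z_{\rm old}\rangle. \tag{7}$$
Neither identity depends on the choice of $w$. This matters because the output of Lemma 8 may change unpredictably when its input is rescaled.

**Setup.** Let $h$ be least with $2^h>(\ell+1)nD$, and put $m=Dh>D$. Allocate registers for vectors $v_0,\dots,v_\ell\in A^m$. Also allocate vectors $z_{i,j}\in A^{m^2}$ for $1\le i\le\ell$ and $1\le j\le m$.

View $v\in A^m$ as the $D\times m$ matrix whose columns are the coefficient vectors of its entries. If $v$ is full, the first column of the right inverse from Lemma 8 is an available vector $w(v)\in\mathbb Z_N^m$ with $\langle v,w(v)\rangle=1$. Consequently
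$$\langle v\otimes v,\ w(v)\otimes w(v)\rangle=1.$$
Multiplying $v$ by a unit of $A$ multiplies its matrix on the left by an invertible matrix. It therefore preserves fullness.

Try each of the polynomially many corrections $\beta$ from Lemma 9. Add it to all the $v_i$, test them with Lemma 8, and subtract it again if some test fails. Keep the first successful $\beta$ in clean space. Let $\tau_0,\dots,\tau_\ell$ be the resulting full vectors.

**The program.** Below, $v_{i-1}$ denotes the current contents of that vector.

*Downward sweep.* For $i=\ell,\dots,1$ and each $j$, perform
$$\mathrm{Store}\bigl(v_{i,j},\,z_{i,j};\ \ v_{i-1}\otimes v_{i-1},\ \ w(v_{i-1})\otimes w(v_{i-1})\bigr).$$

*Upward sweep.* For $i=1,\dots,\ell$ and each $j$, perform
$$\mathrm{Load}\bigl(v_{i,j},\,z_{i,j};\ \ \alpha^{e_i}\,v_{i-1}\otimes v_{i-1},\ \ \alpha^{-e_i}\,w(v_{i-1})\otimes w(v_{i-1})\bigr).$$

**Correctness.** When the downward sweep treats level $i$, the vector $v_{i-1}$ still equals $\tau_{i-1}$, so it is full. By (6),
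$$\langle\tau_{i-1}\otimes\tau_{i-1},\ z_{i,j}\rangle=\tau_{i,j}. \tag{8}$$
The vector $z_{i,j}$ is not touched again until its Load.

We claim that the upward sweep leaves $v_i=t_i\tau_i$. This holds for $v_0$, which the sweeps never change. Suppose that it holds for $i-1$. Then $v_{i-1}$ is full, so the Loads at level $i$ are defined. By (7) and (8), they set
$$v_{i,j}=\bigl\langle\alpha^{e_i}t_{i-1}^2\,\tau_{i-1}\otimes\tau_{i-1},\ z_{i,j}\bigr\rangle=t_i\tau_{i,j}.$$
This proves the claim.

**Reading the answer.** The program is a polynomially long sequence of additions, each with an addend available from other registers. Its reverse passes through the same states, so it too evaluates $w$ only on full vectors. By the run–read–undo rule, the final vector $\alpha^e\tau_\ell$ is available in the state before the sweeps. The vector $w(\tau_\ell)$ is available in that state as well. Hence so is
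$$\langle\alpha^e\tau_\ell,\ w(\tau_\ell)\rangle=\alpha^e.$$
Output the requested bit. Then remove the correction $\beta$ and the XOR mask of Section 2, which restores the tape.

**Space.** The subroutines are nested in this order: the final inner product, the sweeps, an addend, Lemma 8, Lemma 7, Lemma 5. Each adds a constant number of layers of CL arithmetic, and none is recursive. The machine therefore uses $O(\log n)$ clean bits and polynomially many catalytic bits. ∎

**Proof of Theorem 1.** Let $f$ be the characteristic polynomial of $M$, and write $f=Xg+f(0)$. Since $f(0)=\pm\det M$, we can compute $X^{-1}=-f(0)^{-1}g$ in $\mathbb Z_N[X]/(f)$. Proposition 10 gives the remainder $F=X^e\bmod f$. By the Cayley–Hamilton theorem, $M^e=F(M)$, and this is computable in CL. ∎

## 6. Inversion and primality

The formula $a^{-1}=a^{p-2}$ would be circular here, because Theorem 1 needs $a^{-1}$ as input. We instead extract the inverse from a power of a matrix of determinant $1$.

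**Lemma 11.** There is a CL algorithm that, given $N\ge2$ and a nonzero $a\in\mathbb Z_N$, either outputs $a^{-1}$ or correctly reports that $N$ is composite.

*Proof.* Even $N$ is trivial. For odd $N$ we know $4^{-1}=((N+1)/2)^2$, which settles the case $a=-4$. Assume $a\ne-4$, and put
$$B=\mathbb Z_N[\varepsilon]/(\varepsilon^2),\qquad s=a+2+\varepsilon,\qquad B'=B[X]/(X^2-sX+1).$$
In the basis $1,\varepsilon,X,\varepsilon X$, multiplication by $X$ has the block matrix $\left(\begin{smallmatrix}0&-I\\I&S\end{smallmatrix}\right)$, where $S$ represents $s$. Its determinant is $1$. Theorem 1 therefore gives $X^N=\gamma_0+\gamma_1X$ with $\gamma_0,\gamma_1\in B$.

Write $\gamma_1=c_0+c_1\varepsilon$, and compute
$$\eta=-c_0c_1,\qquad y=4^{-1}(a+4)\bigl((a+2)\eta-1\bigr).$$
Output $y$ if $ay=1$, and report "composite" otherwise. It remains to show that $ay=1$ when $N=p$ is prime.

We have $(2X-s)^2=\Delta$, where
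$$\Delta=s^2-4=\Delta_0+2(a+2)\varepsilon,\qquad\Delta_0=a(a+4)\ne0.$$
In characteristic $p$,
$$2X^p-s^p=(2X-s)^p=\Delta^{(p-1)/2}(2X-s).$$
Comparing the coefficients of $X$ gives
$$\gamma_1=\Delta^{(p-1)/2}=\Delta_0^{(p-1)/2}\Bigl(1-\frac{a+2}{\Delta_0}\,\varepsilon\Bigr).$$
Since $\Delta_0^{(p-1)/2}=\pm1$, we obtain $\eta=(a+2)/\Delta_0$. Then $(a+2)\eta-1=4/\Delta_0$, and $y=(a+4)/\Delta_0=a^{-1}$. ∎

**Lemma 12.** There is a CL algorithm that, given $N$, $e$ and any square matrix $M$ over $\mathbb Z_N$, either outputs $M^e$ or correctly reports that $N$ is composite.

*Proof.* It suffices to compute $X^e\bmod f$, where $f$ is the characteristic polynomial of $M$. Write $f=X^kg$ with $g$ monic and $g(0)\ne0$. The cases $e<k$ and $g=1$ are immediate. Otherwise,
$$X^e\bmod f=X^k\,(X^{e-k}\bmod g).$$
Lemma 11 either shows that $N$ is composite or inverts $g(0)$. In the second case we know the inverse of $X$ modulo $g$, and Proposition 10 applies. ∎

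**Proof of Theorem 2.** Lemmas 11 and 12 give the statements about $\mathbb F_p$.

For primality, we use the following results of Agrawal, Kayal and Saxena [AKS04]. Let $\nu=|N|$. There is an $r=\nu^{O(1)}$, coprime to $N$, such that the order of $N$ modulo $r$ exceeds $\nu^2$. For such an $r<N$, the number $N$ is prime if and only if

1. $N$ has no prime factor at most $r$;
2. $N$ is not a perfect power; and
3. $(X+a)^N=X^N+a$ in $\mathbb Z_N[X]/(X^r-1)$ for all $1\le a\le r\nu$.

Their test uses a smaller range of $a$. Primes satisfy the identity for every $a$, so enlarging the range is harmless. The finitely many $N$ for which the least suitable $r$ is at least $N$ are handled by a table.

Finding $r$ and checking condition 1 take logarithmic space.

Condition 2 also takes logarithmic space. For $2\le k\le\nu$, write
$$N^{1/k}=(1-y)^{1/k}\cdot\bigl((1-\tfrac12)^{-1/k}\bigr)^\nu,\qquad y=1-N/2^\nu\in(0,\tfrac12].$$
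The binomial series for the exponents $\pm1/k$ have coefficients of absolute value at most $1$. So $O(\nu)$ terms of each determine $N^{1/k}$ to within $1/4$. Evaluating the truncated expression takes only iterated sums, iterated products and division. We then test whether the $k$-th power of the nearest integer equals $N$.

For condition 3, apply Lemma 12 with $e=N$ to the $r\times r$ matrix of multiplication by $X+a$. Reject if it reports that $N$ is composite. Otherwise compare the resulting value of $(X+a)^N$ with $X^{N\bmod r}+a$. ∎

**Proof of Theorem 3.** Suppose that $y=ax\bmod N$ is a prime not dividing $N$. Theorem 2 recognizes this situation and computes $s=N^{-1}\bmod y$. The integer $x(1-sN)/y$ is then an inverse of $a$ modulo $N$.

Let $N$ have $\nu$ bits, with $\nu$ larger than a suitable constant, and let $a$ be a unit. Multiplication by $a$ permutes $\mathbb Z_N$. By Chebyshev's bound, $\Omega(2^\nu/\nu)$ primes below $N$ do not divide $N$. A uniformly random $x\in[0,2^\nu)$ therefore succeeds with probability $\Omega(1/\nu)$.

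There are fewer than $2^{2\nu}$ pairs $(a,N)$. By a union bound, some list of $O(\nu^2)$ values of $x$ contains a successful value for every such pair with $\gcd(a,N)=1$. The advice consists of one such list for each $\nu\le n$.

The machine tries the values in the list. It finds an inverse exactly when $a$ is a unit, and Theorem 1 then gives $a^e$. ∎

## 7. Catalytic logspace and parallel time

**Proof of Theorem 4.** By Theorem 1, CL contains the language
$$\mathrm{POW}=\{(N,a,a',e,j):\ aa'\equiv1\!\!\pmod N\text{ and bit }j\text{ of }a^e\bmod N\text{ is }1\}.$$
Suppose that POW has polynomial-size circuits of depth $O(n^\delta)$. Let $c\ge3/\delta$ be an integer, and put $T=\lambda^c$.

Given a $\lambda$-bit modulus $N$ and a unit $a$, compute $a'=a^{-1}$ by the extended Euclidean algorithm, with a circuit of size $O(\lambda^3)$. Then apply $\lambda$ copies of the circuit for POW in parallel, with $e=2^T$ and one copy for each $j$. Their inputs have length $O(T)$.

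The resulting circuit computes $a^{2^T}\bmod N$. It has size $\mathrm{poly}(\lambda)$ and depth $O(\lambda^3+T^\delta)=O(T^\delta)$. This contradicts $\mathrm{SS}_\delta$.

Finally, every language decidable in polylogarithmic space has circuits of polylogarithmic depth and quasipolynomial size [Bor77]. If POW were such a language, the same construction would contradict the assumption for quasipolynomial size. ∎
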